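# Polynomial Centers and Line Arrangements

Claude

*Autonomous unpublished manuscript*

A *normalized form of degree $d$* is a polynomial 1-form
$$\omega=a\,dx+b\,dy=x\,dx+y\,dy+(\text{terms of degrees }2,\dots ,d).$$
Its vector field is $v=-b\,\partial_x+a\,\partial_y$. We say that $\omega$ *has a center* if $v(H)=0$ for some formal power series $H=(x^2+y^2)/2+\cdots$. When the coefficients are real, Poincaré and Lyapunov showed that this happens exactly when all orbits near the origin are closed.

On homogeneous polynomials, the rotation field $-y\,\partial_x+x\,\partial_y$ is semisimple, and it kills only the multiples of powers of $x^2+y^2$. So one can always solve $v(H)=\sum g_k\,(x^2+y^2)^k$ degree by degree. The $g_k$ are polynomials over $\mathbb Q$ in the coefficients of $\omega$. They generate the *Bautin ideal*, which defines the *center scheme* $\mathcal C_d$. The same induction on degree shows two more things. The points of $\mathcal C_d$ in any $\mathbb Q$-algebra are the normalized forms over that algebra which have a center. For such a form, every formal first integral is a power series in $H$.

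Poincaré's center problem asks for a description of $\mathcal C_d$. For $d=2$ the answer goes back to Dulac [D], and the ideal was found by Bautin [B]. For $d=3$ there are long lists of families, see [Zo] and [BK]. For arbitrary $d$, Ilyashenko [I] showed that the Hamiltonian forms are an irreducible component. His method was extended to generic pencils by Muciño-Raymundo [Mu] and Movasati [Mo1], to logarithmic forms by Movasati [Mo2], and to pull-backs by Zare [Za].

The components in these infinite series are given by formulas with free parameters, so they are unirational. One may ask whether every component can be parametrized like this and, more generally, what the components and singularities of $\mathcal C_d$ can be. I know of no earlier component which is not unirational. We will see that being defined over $\mathbb Q$ is the only restriction.

Call a morphism a *tower* if it is a composition of open immersions and Zariski locally trivial affine space bundles. Locally on its source, a tower over $X$ is an open subscheme of $X\times\mathbb A^k$. Its nonempty fibers are geometrically irreducible and rational.

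**Theorem 1.** *Let $X$ be an affine scheme of finite type over $\mathbb Q$. For every sufficiently large $d$ there are an open subscheme $\Omega\subset\mathcal C_d$ and a surjective tower $\Omega\to X$.*

**Corollary 1.1.** *Up to smooth factors, the singularities of the center schemes are exactly the singularities of schemes of finite type over $\mathbb Q$. In particular, Bautin ideals have components of every multiplicity.*

**Corollary 1.2.** *Every irreducible variety over $\overline{\mathbb Q}$ is stably birational to a geometric irreducible component of $\mathcal C_d$, for all large $d$. In particular some components are not unirational. The group ${\rm Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts faithfully on the set of components of all the $\mathcal C_d$.*

**Corollary 1.3.** *Let $z$ be a point of a real algebraic set $Z$ defined over $\mathbb Q$. For all large $d$, the germ of the set of real centers of degree $d$ at some point is isomorphic to that of $Z\times\mathbb R^k$ at $(z,0)$. Moreover, there are real centers which are not limits of centers of the same degree with rational coefficients.*

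For the multiplicities take $X={\rm Spec}\,\mathbb Q[u]/(u^m)$. For Corollary 1.2, take an affine model of the variety over a number field and regard it as a $\mathbb Q$-scheme. An elliptic curve gives a component which is not unirational, and spectra of number fields give the Galois statement. For Corollary 1.3, note that the fiber over a real point is rational over $\mathbb R$, so it has real points. If $X={\rm Spec}\,\mathbb Q(\sqrt2)$, then $\Omega$ has real points and no rational ones.

In the language of Vakil [V], center schemes satisfy Murphy's law in characteristic zero. As in [V], the proof transfers Mnëv's theorem along smooth morphisms. To control nearby centers we use Ilyashenko's idea of moving the vanishing cycle around by monodromy. What we add is a way to store a line arrangement in the multiple components of the level curves of a first integral, so that every deformation of the center retains it.

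## Line Arrangements

Prescribe which triples among $r$ distinct lines $L_1,\dots,L_r$ of $\mathbb P^2$ are concurrent. The *realization scheme* $Y$ is defined by requiring the determinants of those triples to vanish and all the other determinants to be invertible.

**Theorem 2.** (Mnëv, Lafforgue) *For every affine scheme $X$ of finite type over $\mathbb Q$ there is such a prescription, with $L_1,\dots,L_4$ in general position, for which $Y/{\rm PGL}_3$ is isomorphic to an open subscheme of some $X\times \mathbb A^a$ that maps onto $X$.*

This is [L, Théorème I.14], dualized and tensored with $\mathbb Q$. See also [Mn] and [LV].

The first four lines are a projective frame, so $Y\cong{\rm PGL}_3\times Y/{\rm PGL}_3$. Let $Y_0\subset Y$ be the locus where $L_1$ is the line at infinity $z=0$ and no line contains the origin $(0:0:1)$. Then $Y_0\to X$ is a surjective tower. We always scale the equation $\ell_i$ of a line to have value $1$ at $(0,0,1)$.

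The intersection points of $L_1,\dots ,L_r$ will be called *marked points*. Each line contains at least two of them and misses at least one. If $k_p$ lines pass through the marked point $p$, choose an integer $\mu_p\ge 2k_p+3$. Choose different integers for different points.

## How to make the lines through a point into critical directions

For $t=\infty$, the expression $P-tQ$ will mean $Q$.

**Lemma 2.1.** *Let $e_1,\dots ,e_k\in\mathbb P^1$ be distinct, let $t_1,\dots,t_k\in\mathbb C$ be distinct, and let $\mu\ge 2k+3$. Fix finite sets $E,\Theta\subset\mathbb P^1$. Consider the pairs $(P,Q)$ of binary forms of degree $\mu$ such that $P-t_iQ$ vanishes twice at $e_i$ for each $i$. A general such pair is coprime, and $P/Q$ has $2\mu-2$ distinct critical points with distinct values. Those other than the $e_i$ lie outside $E$ and have values outside $\Theta$.*

**Proof:** We may choose $Q$ freely, and then alter $P$ by any multiple of the form of degree $2k$ with double zeros at the $e_i$. So in general $Q(e_i)\ne0$ and the prescribed zeros are exactly double. Also, for each $t\in\mathbb P^1$, up to four vanishing conditions on $P-tQ$ away from the $e_i$ are independent.

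Add the $t_i$ to $\Theta$, and consider points other than the $e_i$. A common zero of $P$ and $Q$ is 2 conditions with 1 parameter. A triple zero of some $P-tQ$ is 3 conditions with 2 parameters. Two double zeros are 4 conditions with 3 parameters. A double zero in $E$, or one with $t\in\Theta$, is 2 conditions with 1 parameter. So a general pair has none of these. ∎

We now define a scheme $T$ over $Y_0$. A point of $T$ consists of an arrangement in $Y_0$, numbers $t_1=1,t_2,\dots,t_r$, and a pair $(P_p,Q_p)$ for each marked point $p$. Here $P_p$ and $Q_p$ are binary forms of degree $\mu_p$ in the equations of two of the lines through $p$, with
$$Q_p(0,0,1)=1,\qquad P_p\equiv t_iQ_p \pmod{\ell_i^2}\quad\text{for }L_i\ni p .$$
These are linear equations of maximal rank in $(P_p,Q_p)$. We also impose three open conditions.

a) $P_p$ and $Q_p$ are coprime, and their Jacobian $J_p$ has distinct linear factors.

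The factors of $J_p$ give the $L_i$ through $p$, and some *new* lines through $p$. The *value* of a new line is the value of $P_p/Q_p$ on it. The value of $L_i$ is $t_i$.

b) A new line misses the origin and contains only one marked point. No three lines, old or new, meet at an unmarked point.

c) The values of all the lines are finite, nonzero and distinct.

Over any complex point of $Y_0$ we can meet these conditions by applying Lemma 2.1 to one marked point after another. So $T\to X$ is a surjective tower.

After an étale base change we can number all the lines $L_1,\dots,L_n$, with values $t_1,\dots,t_n$. The congruence $P_p\equiv t_iQ_p \pmod{\ell_i^2}$ holds for the new lines through $p$ too. The product $W=\ell_1\cdots\ell_n$ is defined over $T$ itself. We write $A$ for the union of the lines and $M=\mathbb P^2-A$.

The singular points of $A$ are the marked points, of multiplicity $2\mu_p-2$, and some double points. *Every line contains at least three double points.* To see this, intersect it with the new lines through a marked point that it misses.

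## Pencils with Double Lines

Let $\mathcal E$ be the sheaf on $\mathbb P^2_T$ of pairs $(P,Q)\in\mathcal O^2$ such that $J_p^2$ divides $PQ_p-QP_p$ for every $p$. The forms $Q_p$ with $p\in L_i$, and $\ell_j$ with $j\neq i$, are nonzerodivisors modulo powers of $\ell_i$. This is true over any base, because it is true in each fiber. So once the lines are numbered, the condition reads
$$P-t_iQ=\ell_i^2u_i\qquad (i=1,\dots,n).\tag{1}$$

**Lemma 2.2.** *The sheaf $\mathcal E$ is locally free of rank two, and its formation commutes with base change.*

**Proof:** Off $A$ there is no condition. At a smooth point of $A$ on $L_i$, we may choose $Q$ and $u_i$ freely. At a double point $L_i\cap L_j$, we may choose $u_i$ and $u_j$ freely.

At a marked point put $\mu=\mu_p$. The ideal $(P_p,Q_p)$ contains all binary forms of degree at least $2\mu-1$. So $J_p^2=P^*Q_p-Q^*P_p$ for some binary forms $P^*,Q^*$ of degree $3\mu-4>\mu$. Since $P_p,Q_p$ is a regular sequence, each local section of $\mathcal E$ is uniquely
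$$(P,Q)=f\cdot(P_p,Q_p)+f^*\cdot(P^*,Q^*).\tag{2}$$
These descriptions remain valid after any base change. ∎

Fix a large integer $N$. Let $S$ be the scheme over $T$ of pairs $(P,Q)$ of forms of degree $N$ which satisfy (1) and, in the chart $z=1$,
$$P=(x^2+y^2)/2+(\text{terms of degree}\ge3),\qquad Q(0,0)=1 .$$
By Lemma 2.2, Serre's theorems and base change, $S\to T$ is an affine space bundle when $N$ is large. We may also assume that, on each fiber, the sections of $\mathcal E(N)$ vanishing to order three at the origin generate $\mathcal E(N)$ along $A$.

By (1), each $\ell_i$ divides $Q\,dP-P\,dQ$. So
$$\tilde\omega=(Q\,dP-P\,dQ)/W$$
is a polynomial form. Since $\ell_1=z$, its $dx$ and $dy$ coefficients are divisible by $z$. Setting $z=1$ therefore gives a normalized form $\omega$ of degree
$$d=2N-2-n,$$
with first integral $R=P/Q$. We have defined a morphism $\Phi\colon S\to\mathcal C_d$.

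**Theorem 3.** *For every complex point $\tau$ of $T$, the morphism $\Phi$ is smooth at a general point of the fiber $S_\tau$.*

## Proof of Theorem 1

Assume Theorem 3. Let $\Omega\subset S$ be the open set where $\Phi$ is smooth, $P$ and $Q$ are coprime and meet transversally somewhere, and the coefficient $f$ in (2) is nonzero at each marked point. By Theorem 3 and Lemma 3.1 below, $\Omega$ meets every $S_\tau$. So $\Omega\to X$ is a surjective tower.

We show that a complex point of $\Omega$ is determined by $\omega$. A pencil with a transverse base point is not composite, so the field of rational first integrals of $\omega$ is $\mathbb C(R)$. This determines $R$ up to a Möbius transformation. The transformation is fixed by the 2-jet of $R$ at the origin and the value $t_1=1$ at infinity. So we know $P$, $Q$ and $W$.

The marked point $p$ is the only point where $W$ has multiplicity $2\mu_p-2$. The marked points determine $L_1,\dots ,L_r$ in order, and then $R$ gives their values. Finally, by (2), the leading forms of $P$ and $Q$ at $p$ give $(P_p,Q_p)$.

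A smooth morphism which is injective on complex points is an open immersion. So $\Phi$ identifies $\Omega$ with an open subscheme of $\mathcal C_d$.

This proves the theorem for all large $d$ with the parity of $n=r+\sum(2\mu_p-2-k_p)$. For the other parity, add one line in general position to the arrangement of Theorem 2. This preserves the conclusion of that theorem, raises $r$ by one, and raises $\sum k_p$ by an even number. ∎

The rest of the paper proves Theorem 3. From now on we work over $\mathbb C$, with $\tau$ fixed.

## What a General Pencil Looks Like

Let $\mathcal G$ be the space of forms of degree $N-2n$ which vanish to order three at the origin. For $G\in\mathcal G$ we can add $W^2G$ to $P$ or to $Q$ without leaving $S_\tau$. Since $N$ is large, these forms realize arbitrary 2-jets at any two points of $M$ other than the origin.

Let $B$ be the set of base points $P=Q=0$. Let $\Gamma_t$ be the curve $P-tQ=0$, with the double line removed if $t=t_i$.

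**Lemma 3.1.** *A general point of $S_\tau$ has the following properties.*

1) *$B$ is finite, and $f(p)\ne0$ at each marked point. Near $b\in B$ there are holomorphic coordinates $x,y$, of weights $1,w$, in which $\tilde\omega$ is a unit times $x\,dy-wy\,dx$ and $(P,Q)$ is a unit times a coprime pair $(P_b,Q_b)$ of weighted homogeneous polynomials of degree $\mu$. There are four kinds of base point, and all occur:*

| kind | position | $R$ | $w$ | $\mu$ |
|---|---|---|---|---|
| I | in $M$ | $x/y$ | 1 | 1 |
| II | on one line $L_i=\{x=0\}$ | $t_i+x^2/y$ | 2 | 2 |
| III | $L_i\cap L_j$, with $L_i=\{x=0\}$, $L_j=\{y=0\}$ | $\frac{R-t_i}{R-t_j}=x^2/y^2$ | 1 | 2 |
| IV | marked point $p$ | $P_p/Q_p$ | 1 | $\mu_p$ |

2) *Every $L_i$ contains a base point of kind II. It also contains a saddle, meaning a point where $R=t_i+x^2y$ and $\tilde\omega$ is a unit times $2y\,dx+x\,dy$. On $A$, the form $\tilde\omega$ vanishes only at base points and saddles.*

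3) *For every $t\in\mathbb P^1$ the curve $\Gamma_t$ is irreducible. It has at most one singular point in $M$, and that point is a node.*

**Proof:** By generation along $A$, we have $f(p)\neq0$ at marked points and $u_iu_j\ne0$ at double points. By Bertini's theorem, $P$ and $Q$ meet transversally in $M$. For the same reason, the restrictions of $Q$ and $u_i$ to $L_i-{\rm Sing}\,A$ have simple zeros, and none in common.

At a zero of $Q$ on $L_i$ use the coordinates $\ell_i,\ Q/u_i$. At a zero of $u_i$ use $\ell_i,\ u_i/Q$. At a double point use $\ell_i\sqrt{u_i},\ \ell_j\sqrt{u_j}$. At any other smooth point of $A$, the form $\tilde\omega$ is a nonzero multiple of $d\ell_i$.

At a marked point, (2) shows that the leading term of $Q\,dP-P\,dQ$ is a nonzero constant times $J_p\,(x\,dy-y\,dx)$. So $\tilde\omega$ has radial linear part. By Poincaré's linearization theorem (see [IY]), its foliation is radial in suitable coordinates tangent to the given ones. In these coordinates $R$ is constant on lines through $p$, so it equals $P_p/Q_p$.

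The orders of $Q|_{L_i}$ and $u_i|_{L_i}$ at points of ${\rm Sing}\,A$ do not depend on $N$. So both have further zeros, which gives 2). The base points on $A$ contribute only $O(N)$ to the intersection number $N^2$, so kind I occurs.

For fixed $t$, having two singular points in $M-\{0\}$, or one worse than a node, has codimension at least two in $S_\tau$. So a general pencil has no such member. Also $\Gamma_0$, the only member through the origin, has no singular point in $M$ except its node there.

The curve $\Gamma_t$ is smooth at smooth points of $A$. By a) and c), at points of ${\rm Sing}\,A$ it has distinct tangents, and its multiplicity is bounded independently of $N$. If it split into two curves, their intersection number would therefore be bounded independently of $N$. By Bézout's theorem it would be at least $N-3$. ∎

## Where the Vanishing Cycle Goes

Let $\Sigma\subset\mathbb P^1$ consist of $\infty$, the $t_i$, and the critical values of $R$ in $M-B$. For $t\notin\Sigma$ put $C_t=\Gamma_t-B$. These curves form a locally trivial family of punctured Riemann surfaces. Let $\delta$ be the cycle which vanishes at the origin. Let $V_t\subset H_1(C_t;\mathbb C)$ be the span of all its transports along paths in $\mathbb P^1-\Sigma$.

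**Lemma 3.2.** *For a general point of $S_\tau$, every class in $H^1(C_t;\mathbb C)$ which vanishes on $V_t$ is represented by a form*
$$\varphi_0\,\frac{dQ}{Q}+\sum_{i=1}^n\varphi_i\,\frac{d\ell_i}{\ell_i},\qquad N\varphi_0+\sum_{i=1}^n\varphi_i=0 .\tag{3}$$

**Proof:** Restrict to a dense Zariski open set of pencils $s$ where Lemma 3.1 holds and the sets $\Sigma$ form a covering space. Over the space of pairs $(s,t)$ with $t\notin\Sigma$, the curves $C_t$ form a locally trivial family, and the $V_t$ form a local subsystem.

Fix such a pair and put $F=P-tQ$. Replacing $P$ by $P+W^2G$ gives curves
$$F+W^2G=0,\qquad G\in\mathcal G,$$
with $Q$ unchanged. For $G$ in a Zariski open set $\mathcal G'\ni0$ we stay in our space of pairs. Hence *$V_t$ is invariant under $\pi_1(\mathcal G')$.*

All these curves meet $A$ in the same points. At each of these points they have the same tangent cone, since $W^2$ vanishes there to higher order than $F$. So nothing degenerates along $A$, for any $G\in\mathcal G$.

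The pairs $(G,m)$ with the curve singular at $m\in M$ form an affine space bundle over $M-\{0\}$. So the closure of their image is an irreducible hypersurface $\Delta\subset\mathcal G$, and $0\notin\Delta$. At a general point of $\Delta$ the curve has just one node in $M$, and it is transverse to $Q=0$ in $M$. Call the resulting vanishing cycles in $C_t$ *nodal cycles*. By Picard–Lefschetz theory [La], they are all conjugate under $\pi_1(\mathcal G')$ up to sign. The monodromy belonging to a nodal cycle $\gamma$ is $c\mapsto c\pm(c\cdot\gamma)\gamma$.

*Step 1. Let $C^+=\Gamma_t\cap M$. The nodal cycles span the kernel of $H_1(C^+)\to H_1(M)$.*

Take a general $G$, and let
$$E=\{(m,\lambda)\in M\times\mathbb C\mid F+\lambda W^2G=0 \text{ at } m\}.$$
After blowing up ${\rm Sing}\,A$, the map $E\to\mathbb C$ becomes a proper family with some constant sections removed. It is a submersion except at finitely many nodes. So, up to homotopy, $E$ is $C^+$ with discs attached along nodal cycles.

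On the other hand, $E$ is obtained by blowing up $M$ at the transverse intersections $F=G=0$ and deleting the strict transform of $G=0$. Each component of the deleted curve meets an exceptional curve, and its meridian contracts in what remains of that exceptional curve. Thus $H_1(E)=H_1(M)$, which proves Step 1.

*Step 2. $V_t$ contains all the nodal cycles.*

By the monodromy formula and conjugacy, it is enough to find a nodal cycle $\gamma$ with $\delta\cdot\gamma\ne0$. Suppose there is none. By Step 1, the class $c\mapsto\delta\cdot c$ on $C^+$ comes from $H^1(M)$, so it is some $\sum c_i\,d\ell_i/\ell_i$. It vanishes on a small loop around a base point of kind II on $L_i$, so each $c_i=0$. Then $\delta$ is zero in the homology of the smooth compactification of $C_t$. But $\delta$ does not separate, because $\Gamma_0$ is irreducible.

*Step 3. Write $[b]$ for a small loop in $C_t$ around $b$. Then $[b]-[b']\in V_t$ for all base points $b,b'$ of kind I.*

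Choose a smooth point $m\in M$ of the curve $Q=0$. Choose $G_0$ whose curve has a node at $m$ with both branches transverse to $Q=0$. For $G\in\mathcal G'$ near $G_0$, the curve meets a small ball around $m$ in an annulus containing two base points $b,b'$.

Moving the node slightly off $Q=0$ leaves one base point on each branch. So there is a nodal cycle $\gamma$ in the annulus separating $b$ from $b'$. With suitable orientations $\gamma=\beta+[b]$, where $\beta$ is a boundary circle of the annulus.

The pairs $(G,b)$ near $(G_0,m)$ form a connected manifold. So some loop in $\mathcal G'$ near $G_0$ exchanges $b$ and $b'$. This loop fixes $\beta$, so $\beta+[b']\in V_t$, and $[b]-[b']\in V_t$.

Finally, the curve $Q=0$ is irreducible, and passing through two distinct points of it in $M$ imposes independent linear conditions on $G$. So the variety of triples $(G,b,b')$ is irreducible, and $\pi_1(\mathcal G')$ is doubly transitive on the base points of kind I. This proves Step 3.

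Now take a class which vanishes on $V_t$. By Step 3 it has the same residue $\varphi_0$ at all base points of kind I. Subtract $\varphi_0\,d\log(Q/z^N)$. The difference extends to $C^+$. It still vanishes on the nodal cycles, since they contract in $M-\{Q=0\}$. By Step 1 it comes from $H^1(M)$, which consists of the classes $\sum c_i\,d\ell_i/\ell_i$ with $\sum c_i=0$. ∎

## Extending the First Integral

We prove Theorem 3 with the infinitesimal lifting criterion. Let $s=(P,Q)$ satisfy Lemmas 3.1 and 3.2. Let $\Lambda'\to\Lambda$ be a surjection of local Artin $\mathbb C$-algebras with one dimensional kernel $\mathbb C\varepsilon$. Suppose that $s_\Lambda\in S(\Lambda)$ deforms $s$, and that $\omega'\in\mathcal C_d(\Lambda')$ lifts $\Phi(s_\Lambda)$. We have to lift $s_\Lambda$ to a point $s'\in S(\Lambda')$ with $\Phi(s')=\omega'$.

We use holomorphic functions with coefficients in $\Lambda'$. Let $\tilde\omega'$ be the homogenization of $\omega'$. Let $v'$ denote a local vector field dual to it under some area form, and let $v$ be its reduction to $\mathbb C$. Put $U=\mathbb P^2-B$.

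Choose any forms $\hat P,\hat Q$ lifting $P_\Lambda,Q_\Lambda$, and put $\hat R=\hat P/\hat Q$. Then
$$v'(\hat R)=\varepsilon h .$$
Here $h$ is a local section of $R^*T\mathbb P^1$, that is, a holomorphic function divided by $Q^2$. The other lifts of the map $R_\Lambda\colon U\to\mathbb P^1$ are $\hat R-\varepsilon g$, where $g$ is a section of the same bundle. Such a lift is a first integral of $\omega'$ exactly when $v(g)=h$.

The rule $\alpha(v)=h$ defines a holomorphic 1-form $\alpha$ on each $C_t$. Changing $\hat P$ and $\hat Q$ changes $\alpha$ by an exact form.

**Lemma 3.3.** *The form $\alpha$ is exact on $C_t$ for every $t\notin\Sigma$.*

**Proof:** Let $H'$ be a formal first integral of $\omega'$, as in the definition of a center. Then $R_\Lambda$ is a power series in the reduction of $H'$. Lifting this series gives a formal first integral of $\omega'$ which lifts $R_\Lambda$. So $v(g)=h$ has a formal solution at the origin.

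Take Morse coordinates with $R=\xi\zeta$, and scale $v$ to $\xi\partial_\xi-\zeta\partial_\zeta$. Formal solvability says that the Taylor series of $h$ has no terms $(\xi\zeta)^k$. Hence $\int_\delta\alpha=0$. By analytic continuation, $\alpha$ vanishes on $V_t$. So it is cohomologous to a form (3), with coefficients $\varphi_i(t)$.

We compute these by residues. At a base point use the coordinates of Lemma 3.1, and scale $v$ to $e=x\partial_x+wy\partial_y$. Write $h=K/Q_b^2$ with $K$ holomorphic, and let $K_j$ be the part of $K$ of weighted degree $j$. Along an orbit of $e$, the residue of $\alpha$ is the constant value of
$$h_0=K_{2\mu}/Q_b^2 .$$
At kinds I and II, this is a polynomial of degree at most two in $t$. (At kind II, $K_4$ is a combination of $x^4$, $x^2y$ and $y^2$.) The residues of (3) at kinds I, II and III are
$$\varphi_0,\qquad \varphi_i+2\varphi_0,\qquad\varphi_i+\varphi_j+2\varphi_0 .$$
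So $\varphi_0,\dots,\varphi_n$ are polynomials in $t$ of degree at most two.

Now fix one index $j$. By lifting $Q_\Lambda$ and the terms $t_j,\ell_j,u_j$ of (1), we can choose $\hat P=\hat t_j\hat Q+\hat\ell_j^{\,2}\hat u_j$. Then $\hat\ell_j$ divides $\varepsilon K$. The quotient by $\hat\ell_j$ is flat over $\Lambda'$, so $\ell_j$ divides $K$. At base points of kinds II and III on $L_j$, it follows that $h_0$ vanishes on $L_j$. Letting the orbit tend to $L_j$, we get
$$(\varphi_j+2\varphi_0)(t_j)=0,\qquad(\varphi_i+\varphi_j+2\varphi_0)(t_j)=0$$
whenever $L_i\cap L_j$ is a double point. So $\varphi_i(t_j)=0$ for these pairs.

Each line contains three double points, so $\varphi_i=0$ for $i\geq1$. Then the relation in (3) gives $\varphi_0=0$. ∎

**Lemma 3.4.** *The equation $v(g)=h$ has a holomorphic solution on all of $U$.*

**Proof:** Take a base point $b$ of kind I. By Lemma 3.3 we have $K_2=0$ there, so
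$$g=Q_b^{-2}\sum_{j\ne2}K_j/(j-2)$$
is a solution on a punctured ball around $b$. Each $C_t$ is connected and passes through this ball. Integrating the exact form $\alpha$ along the $C_t$ extends $g$ to $R^{-1}(\mathbb P^1-\Sigma)$.

Only finitely many leaves remain. In a flow box with $v=\partial_x$, the difference $g-\int h\,dx$ depends only on $y$. So if $g$ extends holomorphically across one point of a leaf, it extends across the whole leaf. It extends across isolated points by Hartogs' theorem. Every $\Gamma_t$ is irreducible and contains $b$, so $g$ extends to $M-B$.

To cross $L_i$, go to a saddle on it and scale $v$ to $x\partial_x-2y\partial_y$. On a small bidisc, $g$ is holomorphic for $x\ne0$. So it has a Laurent expansion $\sum g_{jk}x^jy^k$ with $k\ge0$. Since $h$ is holomorphic, $(j-2k)g_{jk}=0$ when $j<0$. Thus all terms with $j<0$ vanish. So $g$ extends near the saddle, and then along $L_i-B$. ∎

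We now have a first integral $R'=\hat R-\varepsilon g$ of $\omega'$ on $U$. The next lemma describes it near the base points.

**Lemma 3.5.** *At each base point, the coordinates $x,y$ lift to coordinates $x',y'$ over $\Lambda'$ in which $v'$ is a unit times $x'\partial_{x'}+wy'\partial_{y'}$, and $R'=P_b'/Q_b'$ for weighted homogeneous lifts of $P_b$ and $Q_b$.*

**Proof:** Scale $v'$ so that $v=e$. We prove the statement, with a constant unit, for any deformation of $e$ with a first integral deforming $P_b/Q_b$ on a punctured neighborhood. We use induction on the length of the Artin algebra. Lifting the coordinates, the constant and the polynomials from the previous stage, we have
$$v'=c\,e+\varepsilon\xi,\qquad R'=\hat P_b/\hat Q_b+\varepsilon K/Q_b^2,$$
where $K$ is holomorphic by Hartogs' theorem.

A change of coordinates by $\varepsilon\zeta$ changes $\xi$ by $\pm[e,\zeta]$. Bracketing with $e$ multiplies a vector field of weight $j$ by $j$. So we may assume $\xi$ has weight zero.

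The equation $v'(R')=0$ now says $\xi(R)+e(K/Q_b^2)=0$. The first term has weight zero, and the second has no part of weight zero. So both vanish. Hence $\xi$ is a constant multiple of $e$, and $K$ is weighted homogeneous of degree $2\mu$.

Every such $K$ lies in the ideal $(P_b,Q_b)$. When $w=1$ this is because $2\mu\ge2\mu-1$, and when $w=2$ the ideal is $(x^2,y)$. So $K$ can be absorbed by changing $\hat P_b$ and $\hat Q_b$. ∎

By Hartogs' theorem $g=G/Q^2$, where $G$ is a form of degree $2N$. Near a base point, $(P_\Lambda,Q_\Lambda)$ and the reduction of $(P'_b,Q'_b)$ define the same map on a punctured neighborhood. So they differ by a unit, again by Hartogs' theorem. Lifting that unit, we can write
$$(\hat P,\hat Q)=\text{unit}\cdot(P'_b,Q'_b)+\varepsilon(a,c),$$
and then $G=Qa-Pc$. Thus $G$ lies locally in the ideal $(P,Q)$. By Max Noether's theorem, $G=Qa-Pc$ for global forms $a,c$ of degree $N$. Therefore
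$$R'=P'/Q',\qquad P'=\hat P-\varepsilon a,\quad Q'=\hat Q-\varepsilon c .$$
Near each base point, $(P',Q')$ is a unit times $(P'_b,Q'_b)$.

## Recovering the Lines

We can now finish the proof of Theorem 3. Since $R'$ is a first integral and $\tilde\omega$ has only finitely many zeros,
$$Q'\,dP'-P'\,dQ'=W'\,\tilde\omega'\tag{4}$$
for a form $W'$ of degree $n$ which lifts $W_\Lambda$.

*The curve $W'=0$ is an arrangement with the same concurrences as $A$.* A singular point of $A$ is a base point with $w=1$. By Lemma 3.5 and (4), near this point $W'$ is a unit times the Jacobian of $P'_b$ and $Q'_b$. By Hensel's lemma this Jacobian is a product of linear forms in $x',y'$, one for each line through the point.

So for each $i$ the local branches of $W'=0$ along $L_i$ patch together to a relative Cartier divisor deforming $L_i$. Since $H^1(\mathbb P^2,\mathcal O)=0$, this divisor is a line $\ell_i'=0$. It lifts the corresponding line of $s_\Lambda$, and $W'$ is a constant times $\prod\ell'_i$. If several of the $L_i$ meet at a marked point, the corresponding $\ell'_i$ all vanish at the $\Lambda'$-point $x'=y'=0$. So $\ell_1',\dots,\ell_r'$ give a point of $Y(\Lambda')$.

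*The lines are still double.* By (4), $dR'$ is divisible by $\ell'_i$. So $R'$ has a constant value $t'_i$ on that line, and $R'-t'_i$ is divisible by $(\ell'_i)^2$. Thus
$$P'-t_i'Q'=(\ell'_i)^2u'_i .\tag{5}$$
At the deformed marked point, $P'$ and $Q'$ vanish to order $\mu_p$. Let $(P'_p,Q'_p)$ be their leading forms, scaled so that $Q'_p(0,0,1)=1$. By (2), they lift the corresponding data of $s_\Lambda$. By (5), $P'_p\equiv t'_iQ'_p$ modulo $(\ell'_i)^2$ for all $2\mu_p-2$ lines through the point. So these lines are exactly the factors of their Jacobian.

*The first line stays at infinity.* Write $\ell'_1=z+\varepsilon a(x,y)$, with $a$ linear. By (4) and (5),
$$(W'/\ell_1')\,\tilde\omega'=2Q'u'_1\,d\ell'_1+\ell'_1\,(Q'\,du'_1-u'_1\,dQ').$$
Because $\omega'$ has degree at most $d$, the left side pulls back to zero on the plane $z=0$. The right side then gives $d(a^2u_1/Q)=0$ on $L_1$. But $u_1/Q$ has a simple zero at a saddle, so $a^2u_1/Q$ cannot be a nonzero constant. Hence $a=0$.

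*Normalizing.* By (4), near the origin $R'=c_0+c_1(x^2+y^2)/2+\cdots$, where the omitted terms have degree at least three. The numbers $c_0$, $c_1-1$ and $t_1'-1$ are multiples of $\varepsilon$. A Möbius transformation congruent to the identity modulo $\varepsilon$ makes all three zero. Apply it to $(P',Q')$, the $t'_i$ and the $(P'_p,Q'_p)$, and rescale so that $Q'$ and the $Q_p'$ have value $1$ at the origin. Then (4) gives $W'=\prod\ell'_i$.

Conditions a), b) and c) are open, so they hold automatically. We have found a point $s'\in S(\Lambda')$ which lifts $s_\Lambda$, and (4) says that $\Phi(s')=\omega'$. This proves Theorem 3, and with it Theorem 1. ∎

## Some Further Remarks

The degrees in Theorem 1 are large, and I have not tried to estimate them. In particular, the theorem says nothing about whether all components of $\mathcal C_3$ are unirational.

Every center we constructed has a rational first integral. So Theorem 1 puts no obstacle in the way of classifying centers by their *mechanism*, such as integrability or reversibility. It shows that such a classification would leave the geometry of the components undetermined, since rational first integrals alone already produce every variety over $\overline{\mathbb Q}$, up to stable birational equivalence.

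---

[B] N. N. Bautin, On the number of limit cycles appearing with variation of the coefficients from an equilibrium state of the type of a focus or a center, Mat. Sb. 30 (1952), pp. 181–196.

[BK] H.-C. Graf von Bothmer and J. Kröker, A survey of the Poincaré center problem in degree 3 using finite field heuristics, preprint (2010).

[D] H. Dulac, Détermination et intégration d'une certaine classe d'équations différentielles ayant pour point singulier un centre, Bull. Sci. Math. 32 (1908), pp. 230–252.

[I] Yu. S. Ilyashenko, The origin of limit cycles under perturbation of the equation $dw/dz=-R_z/R_w$, where $R(z,w)$ is a polynomial, Math. USSR-Sb. 7 (1969), pp. 353–364.

[IY] Yu. Ilyashenko and S. Yakovenko, Lectures on Analytic Differential Equations, Grad. Stud. Math. 86, Amer. Math. Soc. (2008).

[L] L. Lafforgue, Chirurgie des grassmanniennes, CRM Monograph Series 19, Amer. Math. Soc. (2003).

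[La] K. Lamotke, The topology of complex projective varieties after S. Lefschetz, Topology 20 (1981), pp. 15–51.

[LV] S. H. Lee and R. Vakil, Mnëv–Sturmfels universality for schemes, in A Celebration of Algebraic Geometry, Clay Math. Proc. 18 (2013), pp. 457–468.

[Mn] N. E. Mnëv, The universality theorems on the classification problem of configuration varieties and convex polytopes varieties, Lecture Notes in Math. 1346 (1988), pp. 527–543.

[Mo1] H. Movasati, Abelian integrals in holomorphic foliations, Rev. Mat. Iberoamericana 20 (2004), pp. 183–204.

[Mo2] H. Movasati, Center conditions: rigidity of logarithmic differential equations, J. Differential Equations 197 (2004), pp. 197–217.

[Mu] J. Muciño-Raymundo, Deformations of holomorphic foliations having a meromorphic first integral, J. Reine Angew. Math. 461 (1995), pp. 189–219.

[V] R. Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, Invent. Math. 164 (2006), pp. 569–590.

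[Za] Y. Zare, Center conditions: pull-back of differential equations, Trans. Amer. Math. Soc. 372 (2019), pp. 3167–3189.

[Zo] H. Żołądek, The classification of reversible cubic systems with center, Topol. Methods Nonlinear Anal. 4 (1994), pp. 79–136.
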